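\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\ph}{\varphi}
\newcommand{\1}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dd}{\mathrm{d}}

\title{Classification of the local stochastic flows\\ of fractional Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every Hurst index $H\in(0,1)$, we describe all the continuous, stationary, spatially smooth stochastic flows that depend locally on a multidimensional fractional Brownian motion $B$. Extra randomness is allowed, and neither moments nor H\"older regularity are assumed. Each such flow solves a differential equation driven by $B$, by the Hermite processes of $B$ and by an independent Brownian vector field. When $H\le 1/4$, the vector fields in front of $B$ must commute. The same description applies to every flow that is a limit in law of local approximations, however they are renormalized. In particular, locality forces the rough path solution when $1/4<H\le1/2$, and non-commuting equations have no local solution flow when $H\le1/4$.
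\end{abstract}

\section{Introduction}

Let $B=(B^1_t,\dots,B^d_t)_{t\in\R}$ be a fractional Brownian motion (fBm) with independent components and Hurst index $H\in(0,1)$. Write $h_k$ for the monic Hermite polynomial of degree $k$. Given a multi-index $\alpha\in\N^d$ of length $k=|\alpha|\ge2$, set
\begin{equation}\label{G}
G^\alpha_\e(t)=\e^{-k(1-H)}\int_0^t\prod_{i=1}^d h_{\alpha_i}\Big(\frac{B^i_{u+\e}-B^i_u}{\e^H}\Big)\,\dd u .
\end{equation}
Two families of thresholds are known to govern the nonlinear functionals of $B$ as $\e\to0$:
\begin{itemize}
\item if $H>1-\frac1{2k}$, then $G^\alpha_\e(t)$ converges in $L^2$ to a Hermite process $Z^\alpha_t$ \cite{DM,Ta}; otherwise it diverges and, after normalization, tends in law to a Brownian motion independent of $B$ \cite{BM,GS,DNN};
\item if $H>1/4$, then the L\'evy areas of the usual approximations of $B$ converge, and equations driven by $B$ can be solved by rough path theory \cite{CQ}; otherwise the areas diverge and, after normalization, have a Gaussian limit independent of $B$ \cite{DNN,Ha}.
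\end{itemize}
Darses, Nourdin and Nualart \cite{DNN} asked whether a limit depending on $B$ survives below these thresholds, and they found one in the space of Hida distributions.

All these results concern particular approximations. They leave open whether some other renormalization could produce new functionals of the fractional noise, or could give a meaning to $\dd X=\sum_iV_i(X)\,\dd B^i$ when $H\le1/4$. Any limit of such a procedure is \emph{local}: what it does during a time interval depends only on the noise in that interval. In this paper we determine all the smooth flows with this property.

Let $\F_{s,t}$ be the completed $\sigma$-field generated by the increments of $B$ in $[s,t]$. Endow $C^\infty=C^\infty(\R^m;\R^m)$ with locally uniform convergence of all derivatives. A \emph{local flow} is a family $\ph=(\ph_{s,t})_{s\le t}$ of random elements of $C^\infty$, defined jointly with $B$, such that:
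\begin{enumerate}
\item[$(\mathrm H_1)$] almost surely, $(s,t)\mapsto\ph_{s,t}$ is continuous, $\ph_{s,s}=\id$, and $\ph_{u,t}\circ\ph_{s,u}=\ph_{s,t}$ for $s\le u\le t$;
\item[$(\mathrm H_2)$] the law of $(B_{r+\cdot}-B_r,\ph_{r+\cdot,r+\cdot})$ does not depend on $r$;
\item[$(\mathrm H_3)$] given $B$, the maps $\ph_{t_0,t_1},\dots,\ph_{t_{n-1},t_n}$ are independent for all $t_0<\dots<t_n$, and the conditional law of $\ph_{s,t}$ is $\F_{s,t}$-measurable.
\end{enumerate}
Condition $(\mathrm H_3)$ holds when each $\ph_{s,t}$ is $\F_{s,t}$-measurable. We then say that the flow is \emph{strong}. The general form of $(\mathrm H_3)$ is the one that is preserved by limits in law.

Put $H_k=1-k(1-H)$, $H_\alpha=H_{|\alpha|}$ and
\[
\K=\{0,1\}\cup\{k\ge2:\ H>1-\tfrac1{2k}\},\qquad \A=\{\alpha\in\N^d:\ |\alpha|\in\K\}.
\]
Both sets are finite. We complete the Hermite processes with $Z^0_t=t$ and $Z^{e_i}=B^i$, and we write $V_i$ for $V_{e_i}$. Our main result is the following.

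\begin{theo}\label{main}
Let $H\in(0,1)$ and let $\ph$ be a local flow. There exist deterministic smooth vector fields $(V_\alpha)_{\alpha\in\A}$ and a centered $C^\infty$-valued Brownian motion $M$, independent of $B$, such that every trajectory $X_t=\ph_{s,t}(x)$ solves
\begin{equation}\label{eq}
\dd X_t=\sum_{\alpha\in\A}V_\alpha(X_t)\,\dd Z^\alpha_t+M(X_t,\dd t).
\end{equation}
The last term is an It\^o differential, and it vanishes if $\ph$ is strong. As for the sum:
\begin{itemize}
\item if $H>1/2$, then it is taken in the Young sense (Hermite processes occur only for $H>3/4$);
\item if $1/4<H\le1/2$, then it is taken in the rough path sense, with the canonical lift of $B$;
\item if $H\le1/4$, then $[V_i,V_j]=0$ for all $1\le i,j\le d$, and it is taken in the Doss--Sussmann sense.
\end{itemize}
Conversely, every such equation generates a local flow, provided that the $V_\alpha$ and the covariance function of $M_1$ are bounded together with all their derivatives.
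\end{theo}

Section \ref{sec:eq} gives the precise meaning of (\ref{eq}). A first consequence is that the classical central and non-central limit theorems already exhibit all the drivers that can arise.

\begin{cor}\label{limits}
For $\e>0$, let $\ph^\e_{s,t}(x)$ be $\F_{s-\e,t+\e}$-measurable random vectors. Assume that the finite-dimensional distributions of $(B,\ph^\e)$ converge, as $\e\to0$, to those of a pair $(B,\ph)$ satisfying $(\mathrm H_1)$ and $(\mathrm H_2)$. Then $\ph$ is a local flow, and so it has the form given in Theorem \ref{main}.
\end{cor}

This applies, for instance, to the flows of $\dot x_t=F_\e(x_t,B_{t+\e}-B_t)$ with arbitrary functions $F_\e$, for which $(\mathrm H_2)$ is automatic. A second consequence concerns a prescribed equation.

\begin{cor}\label{nogo}
Let $W_1,\dots,W_d$ be vector fields and let $\ph$ be a local flow such that, for each $x$,
\[
t^{-H}\Big(\ph_{0,t}(x)-x-\sum_iW_i(x)B^i_t\Big)\longrightarrow0\quad\text{in probability as }t\downarrow0 .
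\]
If $H\le1/4$, then the $W_i$ commute. If $1/4<H\le1/2$ and $\ph$ is strong, then $\ph$ is the flow of the canonical rough equation $\dd X=V_0(X)\,\dd t+\sum_iW_i(X)\,\dd B^i$ for some smooth $V_0$.
\end{cor}

Let us compare these statements with earlier work. For independent increments, converse theorems of this kind are due to Hunt \cite{Hu} on Lie groups and to Baxendale \cite{Ba} for diffeomorphisms. For semimartingale flows, see Kunita \cite{Ku} and Arnold and Scheutzow \cite{AS}. Neither structure is available when $H\ne1/2$, and we know of no earlier converse theorem for general flows in that case.

Dobrushin and Kelbert \cite{DK} described local \emph{additive} functionals of Gaussian fields through their chaos expansions. The closest work to ours is that of Chevyrev and Ferrucci \cite{CF}. They classify the local rough path lifts of fBm that are square-integrable or scale-invariant, and they show that there are none when $H\le1/4$ and $d\ge2$. Han \cite{Han} studies this threshold further and proves, in particular, an automatic square-integrability theorem for local lifts. A lift is a flow of translations of a nilpotent group with a prescribed first level, so Chen's identity is linear in the unknown at each level. Theorem \ref{main} treats arbitrary nonlinear flows, possibly randomized, and does not presuppose that they come from a lift or from any equation. On the other hand, it assumes stationarity, which \cite{CF} does not.

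Equations of the form (\ref{eq}) have been obtained as limits of specific models. Gehringer and Li \cite{GL} find Hermite and Brownian drivers in fractional homogenization. For $H\le1/4$, Hairer \cite{Ha} damps a mollified fBm and finds a diffusion along the Lie brackets, in which $B$ no longer appears. Corollaries \ref{limits} and \ref{nogo} show that no local procedure can retain non-commuting fields in front of $B$. Locality is essential here: non-local lifts exist for every $H$ \cite{Un,NT}, and they can even be stationary and adapted \cite{Xu}.

The proof has two main ingredients. The first is a sewing lemma for local functionals which holds for \emph{every} positive exponent, and whose only additive outputs are the drivers of (\ref{eq}). It should be compared with the classical sewing lemma \cite{Gu}, the stochastic one of L\^e \cite{Le} and the non-local one of Broux and Zambotti \cite{BZ}. The second is the fact that continuity and locality imply a polynomial bound on the increments of the flow. Together they allow us to subtract the terms of (\ref{eq}) from $\ph$ one at a time.

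Section \ref{sec:pre} contains Gaussian estimates and the definition of a solution. The two ingredients are proved in Sections \ref{sec:sew} and \ref{sec:reg}. Section \ref{sec:com} establishes commutation for $H\le1/4$, and Section \ref{sec:proof} completes the proofs.

\section{Local functionals}\label{sec:pre}

Throughout, $\de$ runs over the numbers $2^{-l}$, $l\ge0$, and asymptotic statements refer to $\de\to0$. The norm of $L^p(\Omega)$ is $\|\cdot\|_p$. For an integer $q\ge1$, $K_q$ is the closed ball of radius $q$ in $\R^m$ and $|F|_q=\max_{j\le q}\sup_{K_q}|D^jF|$. We set $|F|_q=\infty$ if $F$ is not defined on $K_q$. We often use the following fact, obtained by iteration: if $u(\de)\in[0,\infty)$ and $n\ge2$ is a fixed power of $2$, then
\begin{equation}\label{rec}
L\,u(\de)\le u(n\de)+C\de^b\ \text{ with }L>n^b\qquad\Longrightarrow\qquad u(\de)=O(\de^b).
\end{equation}

\subsection{The Gaussian space}

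Let $\HH$ be the completion of the $\R^d$-valued step functions for the norm
\[
\|f\|^2=E\Big(\int f\cdot\dd B\Big)^2=c_H\int_\R|\hat f(\xi)|^2|\xi|^{1-2H}\,\dd\xi .
\]
For an interval $I$, let $\HH_I$ be the closure of the step functions supported in $I$. It is also the closure of the smooth functions with compact support in the interior of $I$. The chaos kernels of an element of $L^2(\F_{s,t})$ belong to the spaces $\HH_{[s,t]}^{\otimes k}$.

Let $\HH'$ be the space associated with the index $1-H$. By Plancherel's identity, the pairing $(f,g)=\int f\cdot g$ identifies $\HH'$ with the dual of $\HH$. A function in $W^{1,2}(0,1)$ has a compactly supported extension of comparable norm, and this extension lies in $\HH'$. By scaling,
\begin{equation}\label{dual}
|(f,g)|\le C\de^{1-H}\|f\|\,\|g(\de\,\cdot)\|_{W^{1,2}(0,1)},\qquad f\in\HH_{[0,\de]}.
\end{equation}
In particular, the \emph{mass} $\mu(f)=\int_{[0,\de]^k}f\in(\R^d)^{\otimes k}$ is well defined on $\HH_{[0,\de]}^{\otimes k}$, and
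\begin{equation}\label{mass}
|\mu(f)|\le C_k\de^{1-H_k}\|f\| .
\end{equation}
Let $\tau_j$ be translation by $j$ in all variables, and let $\lambda_j$ be the norm of the bilinear form $\langle f,\tau_jg\rangle$ on $\HH_{[0,1]}$. The first point below is a case of the Helson--Szeg\H{o} theorem \cite{HS}.

\begin{lem}\label{angle}
\begin{enumerate}
\item[(1)] If $f\in\HH_{(-\infty,a]}$ and $g\in\HH_{[a,\infty)}$, then $|\langle f,g\rangle|\le|\cos\pi H|\,\|f\|\|g\|$.
\item[(2)] For $j\ge1$, we have $\lambda_j\le Cj^{2H-2}$. If $f\in\HH_{[0,1]}^{\otimes k}$ and $\mu(f)=0$, then
$|\langle f,\tau_jf\rangle|\le C_kj^{k(2H-2)-1}\|f\|^2$.
\item[(3)] If $I$ and $J$ are disjoint compact intervals, then the inner product is a Hilbert--Schmidt form on $\HH_I\times\HH_J$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We may take $a=0$ and $f,g$ smooth with compact support. Then $\hat f\cdot\overline{\hat g}$ extends holomorphically to the upper half-plane, with rapid decay. Its integral against
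\[
(-\mathrm i\xi)^{1-2H}=|\xi|^{1-2H}\mathrm e^{-\mathrm i\vartheta\operatorname{sgn}\xi},\qquad\vartheta=\pi(\tfrac12-H),
\]
is therefore zero. So we can insert the factor $1-\mathrm e^{-\mathrm i\vartheta\operatorname{sgn}\xi}\cos\vartheta$ in the integral defining $\langle f,g\rangle$. This factor has modulus $|\sin\vartheta|=|\cos\pi H|$.

(2) and (3) For disjoint supports, $\langle f,g\rangle=\iint f(u)\cdot g(v)\,w(v-u)\,\dd u\,\dd v$, where $w(x)=H(2H-1)|x|^{2H-2}$. The kernel is smooth on $I\times J$, so it lies in $W^{1,2}(I)\otimes W^{1,2}(J)$. With (\ref{dual}), this gives (3). For $j\ge2$, the function $w(j+v-u)-w(j)$ has norm $O(j^{2H-3})$ in $W^{1,2}(0,1)^{\otimes2}$. Hence the form $\langle f,\tau_jg\rangle$ differs from $w(j)\,\mu(f)\cdot\mu(g)$ by a form of norm $O(j^{2H-3})$. Taking tensor powers gives (2).
\end{proof}

Set $\rho(j)=\frac12(|j+1|^{2H}+|j-1|^{2H}-2|j|^{2H})$ and $v_k(n)=\sum_{0\le i,j<n}\rho(i-j)^k$. Then $v_1(n)=n^{2H}$. For $k\ge2$, we have $v_k(n)\ge n/2$. Indeed, $\rho\ge0$ if $H\ge1/2$, while for $H<1/2$ we have $\sum_{j\ne0}|\rho(j)|=1$ and $|\rho(j)|\le1/2$ for $j\neq0$. An order $k\ge2$ lies outside $\K$ exactly when $H_k\le1/2$, and in that case
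\begin{equation}\label{vk}
v_k(n)\asymp n\quad\text{if }H_k<\tfrac12,\qquad v_k(n)\asymp n\log 2n\quad\text{if }H_k=\tfrac12 .
\end{equation}

\begin{lem}\label{two}
For $k\ge1$ and $f\in\HH_{[0,1]}^{\otimes k}$, put $S_nf=\sum_{i=0}^{n-1}\tau_if$ and $f_0=f-\mu(f)\1_{[0,1]^k}$. With constants independent of $n$ and $f$,
\[
\|S_nf\|^2\asymp n\|f_0\|^2+v_k(n)|\mu(f)|^2 .
\]
For all large $k$, we have $\frac n2\|f\|^2\le\|S_nf\|^2\le2n\|f\|^2$.
\end{lem}

\begin{proof}
We have $\|S_n(f-f_0)\|^2=v_k(n)|\mu(f)|^2$, and Lemma \ref{angle}(2) gives $\|S_nf_0\|^2\le Cn\|f_0\|^2$. This proves the upper bound.

For the lower bound, we argue by duality. By Lemma \ref{angle}(1) with index $1-H$, multiplication by $\1_{[0,1]}$ is bounded from $\HH'$ to $\HH'_{[0,1]}$. The map from $\HH_{[0,1]}$ to the dual of $\HH'_{[0,1]}$ induced by the pairing is thus bounded below, and so are its tensor powers. Choose a unit vector $g\in(\HH'_{[0,1]})^{\otimes k}$ with $(f_0,g)\ge c\|f_0\|$. Since $(f,g_0)=(f_0,g)$, the upper bound with index $1-H$ yields
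\[
cn\|f_0\|\le n(f,g_0)=(S_nf,S_ng_0)\le C\sqrt n\,\|S_nf\| .
\]
Thus $\sqrt n\|f_0\|\le C\|S_nf\|$, and then $\|S_n(f-f_0)\|\le C\|S_nf\|$ as well. The last assertion holds because $\sum_{j\ge1}\lambda_j^k\to0$ as $k\to\infty$.
\end{proof}

\subsection{Sums of local random variables}

Fix a local flow $\ph$. We work on the canonical space of $(B,\ph)$, where the time shifts $\theta_r$ preserve the probability. Let $\G_{s,t}$ be generated by $\F_{s,t}$ and the maps $\ph_{u,v}$, $s\le u\le v\le t$. By $(\mathrm H_1)$, $(\mathrm H_3)$ and a monotone class argument, the $\sigma$-fields $\G$ of non-overlapping intervals are independent given $B$, and $E[Y|B]$ is $\F_{s,t}$-measurable when $Y$ is $\G_{s,t}$-measurable.

Let $\EE$ be a separable Hilbert space. For $Y\in L^2(\G_{0,\de};\EE)$, we write
\[
\overline Y=E[Y|B],\qquad Y^\circ=Y-\overline Y,\qquad Y'=Y\circ\theta_\de,\qquad S_nY=\sum_{i=0}^{n-1}Y\circ\theta_{i\de}.
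\]
Conditional independence gives
\begin{equation}\label{orth}
\|S_nY\|_2^2=\|S_n\overline Y\|_2^2+n\|Y^\circ\|_2^2 .
\end{equation}

For $\alpha\in\A$ with $k=|\alpha|\ge2$, the variable $Z^\alpha_t$ is the multiple integral with kernel
\[
\lim_{\e\to0}\ \e^{-k}\int_0^t\1_{[u,u+\e]}^{\otimes k}\,\dd u\ \ e_1^{\odot\alpha_1}\odot\dots\odot e_d^{\odot\alpha_d};
\]
see \cite[Section 4.1]{DNN}. The integral over $[t-\e,t]$ contributes $O(\e^{H_k})$. So $Z^\alpha_t$ is $\F_{0,t}$-measurable, and its kernel has mass $t\,e_1^{\odot\alpha_1}\odot\dots\odot e_d^{\odot\alpha_d}$. The same is true for $k\le1$, the mass of a constant being the constant itself. The $Z_t^\alpha$ are mutually orthogonal, $\|Z^\alpha_t\|_p=c_{\alpha,p}t^{H_\alpha}$ and $Z^\alpha_{n\de}=S_nZ^\alpha_\de$. We set $h=\min_{\alpha\in\A}H_\alpha>0$.

For $Y\in L^2(\F_{0,\de};\EE)$, let $\Pi Y=\sum_{\alpha\in\A}c_\alpha(Y)Z^\alpha_\de$ be the unique combination whose kernels of order $k\in\K$ have the same masses as those of $Y$. By (\ref{mass}) and the additivity of the mass,
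\begin{equation}\label{Pi}
|c_\alpha(Y)|\le C\de^{-H_\alpha}\|Y\|_2,\qquad c_\alpha(S_nY)=c_\alpha(Y).
\end{equation}
Hence $\Pi$ is a projection, it is bounded uniformly in $\de$, and $\Pi S_n=S_n\Pi$. Define $\kappa>0$ by $1+\kappa=2/(1+|\cos\pi H|)$.

\begin{lem}\label{loc}
The following estimates hold, with constants independent of $\de$, $n$ and $Y$.
\begin{enumerate}
\item[(1)] If $Y\in L^2(\G_{0,\de};\EE)$, then $\|S_nY\|_2\ge c\,n^{H\wedge1/2}\|Y\|_2$.
\item[(2)] If $Y\in L^2(\F_{0,\de};\EE)$ and $\Pi Y=0$, then $c\sqrt n\,\|Y\|_2\le\|S_nY\|_2\le C\sqrt{n\log2n}\,\|Y\|_2$.
\item[(3)] If $A\in\G_{0,\de}$ and $j\ge1$, then $P(A\cap\theta_{j\de}^{-1}A)\le P(A)^{2/(1+\lambda_j)}\le P(A)^{1+\kappa}$.
\item[(4)] If $p\ge2$, $\e>0$ and $Y\in L^p(\G_{0,\de};\EE)$, then
\[
\big|\,\|S_2Y\|_p-2^{1/p}\|Y\|_p\big|\le\e\|Y\|_p+C_{\e,p}\|Y\|_2 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Points (1) and (2) follow from (\ref{orth}), self-similarity and Lemma \ref{two}, applied in each chaos and to each coordinate in $\EE$. The last assertion of that lemma makes the constants uniform in the order of the chaos.

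Nelson's hypercontractivity theorem \cite[Chapter 5]{Ja} gives $E[FG]\le\|F\|_{1+\lambda}\|G\|_{1+\lambda}$ when $F$ and $G$ are measurable with respect to two Gaussian spaces whose maximal correlation is at most $\lambda$. Taking $F=P(A|B)$ and $G=F\circ\theta_{j\de}$ proves (3).

For (4), let $a=|Y|$ and $L>0$. By (3) and Chebyshev's inequality,
\[
E(a\wedge a')^p\le\int_0^\infty pu^{p-1}P(a>u)^{1+\kappa}\,\dd u\le L^p\|a\|_2^p+L^{-2\kappa}Ea^p,
\]
where the integral was split at $u=L\|a\|_2$. Also, for every $\eta>0$,
\[
\big||Y+Y'|^p-a^p-a'^p\big|\le\eta(a^p+a'^p)+C_\eta(a\wedge a')^p .
\]
Taking $\eta$ small and then $L$ large, we get $|E|S_2Y|^p-2Ea^p|\le\e^pEa^p+C\|a\|_2^p$, which implies (4).
\end{proof}

For a family $(Y_\de)$ of $\EE$-valued variables, $Y_\de\prec\de^\beta$ means that $\|Y_\de\|_p=O(\de^{\beta-\e})$ for all $p<\infty$ and $\e>0$. For random maps, it means that $|Y_\de|_q\prec\de^\beta$ for every $q$. A family of events is \emph{negligible} if its probabilities are $O(\de^N)$ for every $N$.

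Suppose that $\beta>0$ and that $\{|F_\de|_q>\de^{\beta-\e}\}$ is negligible for all $q$ and $\e$. By a diagonal argument, there is $q(\de)\to\infty$ such that $\{|F_\de|_{q(\de)}>1\}$ is negligible. The \emph{truncation} of $F_\de$ is obtained by setting $F_\de=0$ on this event. It is $\prec\de^\beta$, and each of its norms $|\cdot|_q$ is at most $1$ for small $\de$. For truncated families, negligible events affect no estimate of the form $\prec$, even after conditioning on $B$.

\subsection{The differential equation}\label{sec:eq}

Call a family $V=(V_\alpha)_{\alpha\in\A}$ of smooth vector fields \emph{admissible} if $H>1/4$ or if $V_1,\dots,V_d$ commute. Let $\chi=\chi^V$ be the flow, up to explosion, of $\dd X=\sum_\alpha V_\alpha(X)\,\dd Z^\alpha$. For $H>1/2$, this is a Young equation, since $h>1/2$. For $1/4<H\le1/2$, it is a rough equation driven by the canonical lift of $(t,B_t)$, whose H\"older norms of order less than $H$ have all moments \cite{CQ,FV}. For $H\le1/4$, it is given for short times by the formula of Doss and Sussmann \cite{Do,Su}:
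\[
\chi_{s,t}(x)=\Phi_{B_t-B_s}(y_t),\qquad\dot y_t=(\Phi_{B_t-B_s}^*V_0)(y_t),\qquad y_s=x,
\]
where $\Phi_z$ is the time-one map of $\sum_iz_iV_i$ and the star denotes pull-back.

In all cases, $\chi_{s,t}$ is $\F_{s,t}$-measurable and commutes with the shifts. For vector fields that are bounded with all their derivatives, $\chi$ is a continuous flow of smooth diffeomorphisms. The derivatives of these maps and of their inverses are bounded in terms of the vector fields and of the norm of the driver. This is \cite[Section 11.2]{FV} in the first two cases. In the third, it follows from the formula, with the uniform norm of the driver. For general smooth fields, the same facts hold on each ball for short times, by a cutoff or by the formula.

\begin{lem}\label{pert}
If $V$ is admissible, then $\chi^V_{0,\de}-\id$ has an $\F_{0,\de}$-measurable truncation $\psi^V_\de\prec\de^h$. Let $U$ be a second family, with $U_\alpha=0$ whenever $H_\alpha<\beta$. If $H\le1/4$, assume that all the fields $V_i,U_j$, $1\le i,j\le d$, commute. Then
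\[
\psi^{V+U}_\de-\psi^V_\de-\sum_\alpha U_\alpha Z^\alpha_\de\prec\de^{\beta+h}.
\]
\end{lem}

\begin{proof}
Let $z$ be a driver on $[0,1]$ of norm at most $1$, and let $F(a,b)$ be the time-one map of the equation with fields $a_\alpha V_\alpha+b_\alpha U_\alpha$. Regard $(a,b)$ as additional state variables. For $(a,b)$ small and $x\in K_q$, the map $F$ is then smooth in $(a,b,x)$, with bounds uniform in $z$. Moreover, $F(0,0)=\id$ and $\partial_{b_\alpha}F(0,0)=U_\alpha z^\alpha_1$. By Taylor's formula,
\[
|F(a,0)-\id|_q\le C|a|,\qquad\Big|F(a,b)-F(a,0)-\sum_\alpha b_\alpha U_\alpha z_1^\alpha\Big|_q\le C|b|(|a|+|b|).
\]
Take $z^\alpha_t=\de^{\e-H_\alpha}Z^\alpha_{\de t}$. This driver has the law of $\de^\e Z$, so its norm is at most $1$ outside a negligible event. It remains to choose $a_\alpha=\de^{H_\alpha-\e}$ and $b_\alpha=a_\alpha\1_{\{H_\alpha\ge\beta\}}$.
\end{proof}

We define solutions of (\ref{eq}) by the usual flow transformation; compare \cite{CDFO}. Consider a filtration which contains $\sigma(B)$ at all times and for which $M$ is a Brownian motion. Set $a(x)=E[M_1(x)\otimes M_1(x)]$ and
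\[
\Omega^q_{s,t}=\big\{|\chi_{r,r'}-\id|_{q+3}\le\tfrac12\text{ for all }s\le r\le r'\le t\big\}.
\]
This event depends only on $B$, and it occurs for all short enough subintervals of a compact time interval. A continuous adapted process $X$ \emph{solves} (\ref{eq}) if, for all $q$ and $s<t$, on $\Omega^q_{s,t}$ the maps $u_r=\chi_{r,t}$ satisfy
\begin{equation}\label{sol}
\dd[u_r(X_r)]=Du_r(X_r)\,M(X_r,\dd r)+\frac12\sum_{i,j}a^{ij}(X_r)\,\partial_{ij}u_r(X_r)\,\dd r
\end{equation}
for $r\in[s,t]$, up to the first such $r$ with $|X_r|\ge q$. The stochastic integral is that of \cite[Section 3.2]{Ku}. Given $B$, (\ref{sol}) is a classical It\^o equation for $u_r(X_r)$, with coefficients that are smooth in space. Solutions are therefore pathwise unique. When $M=0$, the definition says that $X$ follows $\chi$. By It\^o's formula and continuity, it suffices to check (\ref{sol}) for dyadic $s$ and $t$.

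\section{A sewing lemma for local functionals}\label{sec:sew}

The \emph{defect} of a family $(Y_\de)$ is $\Delta Y_\de=Y_{2\de}-S_2Y_\de$. Throughout this section, $Y_\de$ is $\EE$-valued and $\G_{0,\de}$-measurable, and
\begin{equation}\label{hyp}
Y_\de\prec\de^\gamma\quad\text{and}\quad\Delta Y_\de\prec\de^\beta\qquad\text{for some }\gamma,\beta>0 .
\end{equation}
We first observe that it is enough to estimate second moments.

\begin{lem}\label{up}
Assume (\ref{hyp}). If $\|Y_\de\|_2=O(\de^b)$ for all $b<\beta$, then $Y_\de\prec\de^\beta$.
\end{lem}

\begin{proof}
Let $0<b<\beta$, and take $p$ so large that $3^{1/p}<2^{b\wedge(\gamma/2)}$. By Lemma \ref{loc}(4), we have $\|Y_{2\de}\|_p\le3^{1/p}\|Y_\de\|_p+C\de^b$. Hence $\|Y_\de\|_p\le C'\de^b+3^{l/p}\|Y_{2^{-l}\de}\|_p$, and the last term tends to zero as $l\to\infty$.
\end{proof}

\begin{prop}\label{sew}
Assume (\ref{hyp}).
\begin{enumerate}
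\item[(1)] If each $Y_\de$ is $\F_{0,\de}$-measurable, then there are unique $c_\alpha\in\EE$ such that
\[
Y_\de-\sum_{\alpha\in\A:\,H_\alpha<\beta}c_\alpha Z^\alpha_\de\prec\de^\beta .
\]
\item[(2)] Suppose that $\overline{Y_\de}=0$ for all $\de$. If $\beta\le1/2$, then $Y_\de\prec\de^\beta$. If $\beta>1/2$, then $Y_\de-M_\de\prec\de^\beta$, where $M_\de=\lim_nS_nY_{\de/n}$. The variables $M_\de\circ\theta_{i\de}$ are the increments of a centered $\EE$-valued Brownian motion independent of $B$.
\end{enumerate}
\end{prop}

\begin{proof}
Here $n$ is always a power of $2$. Take any $b<\beta$ so close to $\beta$ that $[b,\beta)$ contains neither $1/2$ nor any $H_\alpha$. Steps 1--3 prove the $L^2$ bound in (1), which suffices by Lemma \ref{up}. Uniqueness follows from the orthogonality of the $Z^\alpha_\de$.

\emph{Step 1. The projection $\Pi Y_\de$.} By (\ref{Pi}), $|c_\alpha(Y_{2\de})-c_\alpha(Y_\de)|\le C\de^{b-H_\alpha}$. If $H_\alpha<b$, then $c_\alpha(Y_\de)=c_\alpha+O(\de^{b-H_\alpha})$ for some $c_\alpha$. If $H_\alpha>b$, then $c_\alpha(Y_\de)=O(\de^{b-H_\alpha})$. Therefore,
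\[
\Big\|\Pi Y_\de-\sum_{H_\alpha<\beta}c_\alpha Z_\de^\alpha\Big\|_2=O(\de^b).
\]

\emph{Step 2. The remainder $U_\de=Y_\de-\Pi Y_\de$.} We have $\Pi\Delta U_\de=0$ and $\|\Delta U_\de\|_2=O(\de^b)$. If $b<1/2$, Lemma \ref{loc}(2) gives $c\sqrt n\,\|U_\de\|_2\le\|U_{n\de}\|_2+C_n\de^b$. For $n$ large, (\ref{rec}) then shows that $\|U_\de\|_2=O(\de^b)$. If $b>1/2$, the same lemma gives
\[
\|S_nU_{\de/n}-S_{2n}U_{\de/2n}\|_2=\|S_n\Delta U_{\de/2n}\|_2\le C\sqrt{n\log2n}\,(\de/n)^b .
\]
So $A_\de=\lim_nS_nU_{\de/n}$ exists in $L^2$, and
\[
\|U_\de-A_\de\|_2=O(\de^b),\qquad\Pi A_\de=0,\qquad A_\de=S_nA_{\de/n}.
\]

\emph{Step 3. The limit $A_\de$ is zero.} Fix $\de$. Let $f_\de$ be the kernel of order $k\ge1$ of a coordinate of $A_\de$, so that $\mu(f_\de)=n\mu(f_{\de/n})$. This mass vanishes if $k\in\K$. If $k\notin\K$, then Lemma \ref{two}, after scaling, gives
\[
\sqrt{v_k(n)}\,(\de/n)^{H_k-1}|\mu(f_{\de/n})|\le C\|f_\de\| .
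\]
Thus $|\mu(f_\de)|\le C_\de\,n^{H_k}v_k(n)^{-1/2}$, which tends to zero by (\ref{vk}). So all the masses vanish, at every scale.

Now pair $f_\de=\sum_i\tau_{i\de/n}f_{\de/n}$ with $g=g_1\otimes\dots\otimes g_k$, where the $g_l$ are smooth. In the $i$th term, split each $g_l$ into the constant $g_l(i\de/n)$ and a remainder. The product of the constants contributes nothing, since the mass is zero. Each other product contains a remainder, which gains a factor $1/n$ in (\ref{dual}). Summing over $i$, we obtain $|(f_\de,g)|\le C\|f_{\de/n}\|$. This is $O(n^{-1/2})$ by Lemma \ref{loc}(2). Hence $f_\de=0$. Since $EA_\de=0$ as well, we conclude that $A_\de=0$.

\emph{Step 4. Proof of (2).} By (\ref{orth}), $S_n$ multiplies the $L^2$ norms of $Y_\de$ and $\Delta Y_\de$ by $\sqrt n$. If $\beta\le1/2$, the claim follows from (\ref{rec}) and Lemma \ref{up}. Let $\beta>1/2$. The case just treated shows that $Y_\de\prec\de^{1/2}$. As in Step 2, $M_\de$ exists in $L^2$, $M_\de=S_nM_{\de/n}$ and $\|Y_\de-M_\de\|_2=O(\de^b)$.

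Fix $\de$ and $e\in\EE$, and put $y=\langle Y_{\de/n},e\rangle$. Given $B$, the variable $S_ny$ is a sum of independent centered terms. The sum of their conditional fourth moments has expectation $O(n^{-1+\e})$. The sum of their conditional variances is $S_n\sigma$, where $\sigma=E[y^2|B]$ satisfies $\|\sigma\|_2=O(n^{-1+\e})$. By the chaos expansion and Lemma \ref{angle}(2), for $\e$ small,
\[
\operatorname{Var}(S_n\sigma)\le\|\sigma\|_2^2\sum_{0\le i,j<n}\lambda_{|i-j|}\longrightarrow0 .
\]
Also, $E[S_n\sigma]\to E\langle M_\de,e\rangle^2$. Lyapunov's central limit theorem now shows that, given $B$, the variable $\langle M_\de,e\rangle$ is centered Gaussian with a deterministic variance. By additivity, this variance is proportional to $\de$. The translates of $M_\de$ are independent given $B$. They therefore define, on dyadic times and then by continuity, a Brownian motion independent of $B$. Finally, apply Lemma \ref{up} to $Y_\de-M_\de$.
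\end{proof}

Proposition \ref{sew} also holds for random maps, with $c_\alpha$ and $M$ taking values in $C^\infty$. To see this, apply it in every Sobolev space $\EE=W^{l,2}(K_q)$. The resulting objects are consistent, by the uniqueness of the $c_\alpha$ and the formula for $M_\de$.

\section{Regularity of local flows}\label{sec:reg}

We now show that continuity alone gives the a priori bound required in (\ref{hyp}). Step 1 below is a second moment argument in the spirit of Berman \cite{Be}. Step 4 adapts the maximal inequalities of Chentsov type in \cite[Section 10]{Bi}.

\begin{prop}\label{reg}
There exists $\gamma>0$ such that $\{|\ph_{0,\de}-\id|_q>\de^\gamma\}$ is negligible for every $q$.
\end{prop}

\begin{proof}
Put $F_\de=\ph_{0,\de}-\id$.

\emph{Step 1. Large increments.} We claim that, for all $q$ and $\eta>0$,
\begin{equation}\label{rare}
P(|F_\de|_q>\eta)=O(\de).
\end{equation}
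Call this probability $\pi$, and suppose that $\de\le\pi\le1/2$. Let $n=\lceil1/\pi\rceil\le1/\de$ and $N=S_n\1_{\{|F_\de|_q>\eta\}}$, so that $1\le EN\le2$. For $j\ge L:=(\log1/\pi)^{1/(2-2H)}$, we have $\pi^{2/(1+\lambda_j)}\le\pi^{2-2\lambda_j}\le C\pi^2$. By Lemma \ref{loc}(3),
\[
EN^2\le n\pi+2nL\pi^{1+\kappa}+Cn^2\pi^2\le C' .
\]
So $P(N\ge1)\ge1/C'$. On the other hand, $\max_{i<1/\de}|\ph_{i\de,(i+1)\de}-\id|_q\to0$ almost surely, by uniform continuity. Hence $\pi\to0$, and $\pi<\de$ for all small $\de$.

\emph{Step 2. Moments at a point.} Let $x\in K_q$ and $y_\de=F_\de(x)\1_{\{|F_\de(x)|\le1\}}$. Fix $n$, a power of $2$, and $\eta\le1/n$. Write $F^i=F_\de\circ\theta_{i\de}$, and suppose that $|F^i|_{q+1}\le\eta$ for all $i<n$. The points $x_i=\ph_{0,i\de}(x)$ then stay within distance $1$ of $x$, and
\[
|x_{i+1}-x_i-F^i(x)|\le\eta|x_i-x|\le3\eta\sum_{j<n}|F^j(x)| .
\]
The second inequality follows from the first by induction, since $(1+\eta)^n\le3$. Using (\ref{rare}) on the complementary event, we obtain, for $p\ge2$,
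\begin{equation}\label{almost}
\|y_{n\de}-S_ny_\de\|_p\le3n^2\eta\|y_\de\|_p+C\de^{1/p},
\end{equation}
where $C$ does not depend on $x$ or $\de$.

Take first the exponent $2$ and $\eta=1/(3n^2)$. By Lemma \ref{loc}(1),
\[
(c\,n^{H\wedge1/2}-1)\|y_\de\|_2\le\|y_{n\de}\|_2+C\de^{1/2}.
\]
From now on, let $p=2/(H\wedge\frac12)$. Choosing $n$ large, we deduce from (\ref{rec}) that $\|y_\de\|_2=O(\de^{1/p})$. Next, take $n=2$ in (\ref{almost}). By Lemma \ref{loc}(4),
\[
(2^{1/p}-\e-12\eta)\|y_\de\|_p\le\|y_{2\de}\|_p+C\de^{1/p}.
\]
Since $\e$ and $\eta$ are arbitrarily small, (\ref{rec}) gives $E|y_\de|^p=O(\de^{b_0})$ for every $b_0<1$, uniformly on $K_q$.

\emph{Step 3. Interpolation.} Sobolev embedding and interpolation give $|F|_q^2\le C\|F\|_{L^p(K_q)}|F|_{q'}$ for some $q'\ge q$. By (\ref{rare}) and Step 2,
\[
P(|F_\de|_q>\de^\gamma)\le P(|F_\de|_{q'}>1)+C\de^{b_0-2p\gamma}\le C'\de^{b_0-2p\gamma}.
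\]
Fix $b_0<1$ and $\gamma>0$, independent of $q$, such that $b=b_0-2p\gamma$ satisfies $b(1+\kappa)>1$. We have shown that
\begin{equation}\label{Pb}
\text{for every $q$, there is $C_q$ such that }P(|F_\de|_q>C_q\de^\gamma)\le C_q\de^b .
\end{equation}

\emph{Step 4. Improving the exponent.} We show that if (\ref{Pb}) holds with $b(1+\kappa)>1$, then it holds with $b(1+\kappa)$ in place of $b$. Iterating this, and then decreasing $\gamma$, proves the proposition.

Call a dyadic interval $[s,t]$ bad if $|\ph_{s,t}-\id|_{q+1}>C_{q+1}(t-s)^\gamma$, and good otherwise. By Lemma \ref{loc}(3), the probability that some dyadic interval contained in $[0,\de]$ has two bad halves is at most
\[
C\sum_{j\ge0}2^j(2^{-j}\de)^{b(1+\kappa)}=O(\de^{b(1+\kappa)}).
\]
Outside this event, we can remove a good half of $[0,\de]$, then a good half of what remains, and so on. This splits $[0,\de]$ into good intervals of lengths $\de/2,\dots,\de/2^j$ and one more interval of length $\de/2^j$. On the latter, the flow tends to the identity as $j\to\infty$.

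The chain rule gives $|f\circ g-\id|_q\le|g-\id|_q+C|f-\id|_{q+1}$ as long as $|g-\id|_q\le1$. Composing the pieces in chronological order, we find that $|F_\de|_q\le C\sum_j(2^{-j}\de)^\gamma\le C'\de^\gamma$ for small $\de$.
\end{proof}

From now on, $Y_\de$ denotes the truncation of $\ph_{0,\de}-\id$. We decrease $\gamma$ so that $\gamma\le h\wedge\frac12$ and $1/\gamma$ is an integer. Thus $Y_\de\prec\de^\gamma$. We will use two Taylor estimates, valid when $|f-\id|_q\le1$ and $|g-\id|_q\le1$:
\begin{equation}\label{tay}
\begin{split}
|F\circ f-F\circ g|_q&\le C|F|_{q+1}|f-g|_q,\\
|F\circ f-F\circ g-(DF\circ g)(f-g)|_q&\le C|F|_{q+2}|f-g|_q^2 .
\end{split}
\end{equation}

\section{The case $H\le1/4$}\label{sec:com}

The obstruction below is the divergence of the second chaos kernel of the L\'evy area, as in \cite{CQ,DNN,CF}. Our task is to find this kernel inside a general flow.

\begin{prop}\label{com}
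Let $H\le1/4$, let $V_1,\dots,V_d$ be smooth vector fields and put $L_\de=\sum_iV_iB^i_\de$. If $Y_\de-L_\de\prec\de^\beta$ for some $\beta>H$, then $[V_i,V_j]=0$ for all $i,j$.
\end{prop}

\begin{proof}
\emph{Step 1. A relation in the second chaos.} We may assume that $\beta\le2H$. On each ball, outside a negligible event, the flow property gives $\Delta Y_\de=Y'_\de\circ(\id+Y_\de)-Y'_\de$. Since $Y_\de\prec\de^H$, it follows from (\ref{tay}) that
\begin{equation}\label{quad}
\Delta Y_\de-\sum_{i,j}(DV_j\,V_i)\,B^i_\de\,(B^j_{2\de}-B^j_\de)\prec\de^{\beta+H}.
\end{equation}
Fix $i\ne j$, a point $x$ and a linear form $\ell$ on $\R^m$. Put $a=\ell(DV_j\,V_i(x))$, $\tilde a=\ell(DV_i\,V_j(x))$ and
\[
\Lambda(s,t)=a\1_{\{s<t\}}+\tilde a\1_{\{s>t\}}.
\]
We must prove that $a=\tilde a$.

In the rest of the proof, $\HH$ is the space of a scalar fBm. Since $H<1/2$, and since (\ref{dual}) controls the low frequencies, $\HH_{[0,1]}^{\otimes2}$ embeds continuously in $L^2([0,1]^2)$. So its elements are functions. Project $\ell(Y_\de(x))$ onto the closed span of the products $\int f\,\dd B^i\int g\,\dd B^j$, and let $f_\de\in\HH_{[0,\de]}^{\otimes2}$ be the kernel of the projection. By (\ref{quad}), for some $\eta>0$,
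\[
f_{2\de}=S_2f_\de+\Lambda\1_{[0,2\de]^2\setminus([0,\de]^2\cup[\de,2\de]^2)}+r_\de,\qquad\|r_\de\|=O(\de^{2H+\eta}).
\]
Here $S_n$ acts on kernels by translation at the relevant scale. By Lemma \ref{two} and (\ref{vk}), it multiplies their norms by a factor comparable to $\sqrt n$. Iterating the relation, we see that $f_\de-r_{\de,n}$ equals $\Lambda$ on $[0,\de]^2$ outside the $n$ diagonal squares of side $\de/n$, where
\[
r_{\de,n}=\sum_{l=1,2,4,\dots,n/2}S_lr_{\de/2l},\qquad\|r_{\de,n}\|\le C\sum_l\sqrt l\,(\de/l)^{2H+\eta}.
\]

\emph{Step 2. A bounded sequence.} If $H=1/4$, then $\|f_\de-r_{\de,n}\|$ is bounded in $n$ for a fixed small $\de$. If $H<1/4$, then $c\sqrt n\|f_\de\|\le\|f_{n\de}\|+C_n\de^{2H}$, and (\ref{rec}) gives $\|f_\de\|=O(\de^{2H})$. In this case, choose $\de=\de(n)$ so small that $\|r_{\de,n}\|\le\de^{2H}$. In both cases, the functions
\[
g_n(s,t)=(f_\de-r_{\de,n})(\de s,\de t)
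\]
are bounded in $\HH_{[0,1]}^{\otimes2}$, and they equal $\Lambda$ outside a set of measure $1/n$. They converge weakly to $\Lambda$ in $L^2([0,1]^2)$, so their Fourier transforms converge pointwise. By Fatou's lemma, $\Lambda\1_{[0,1]^2}$ has finite $\HH^{\otimes2}$ norm. So does $(a-\tilde a)\1_{\{0<s<t<1\}}$.

\emph{Step 3. Conclusion.} The Fourier transform of $\1_{\{0<s<t<1\}}$ is
\[
\frac1{\mathrm i\xi}\int_0^1\big(\mathrm e^{-\mathrm i\zeta t}-\mathrm e^{-\mathrm i(\xi+\zeta)t}\big)\,\dd t .
\]
Its modulus is at least $1/(2\xi)$ when $\xi$ is large and $|\xi+\zeta|\le1$. The integral of its squared modulus against $|\xi\zeta|^{1-2H}$ is thus at least $c\int^\infty\xi^{-4H}\,\dd\xi=\infty$. Hence $a=\tilde a$.
\end{proof}

\section{Proof of Theorem \ref{main} and its corollaries}\label{sec:proof}

We begin with a short-time expansion of the flow.

\begin{prop}\label{exp}
There exist an admissible family $V$ and a centered $C^\infty$-valued Brownian motion $M$, independent of $B$ and with $\G_{s,t}$-measurable increments $M_t-M_s$, such that
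\[
Y_\de=\psi^V_\de+M_\de+Q_\de,\qquad Q_\de\prec\de^{1/2+\gamma},\qquad E[Q_\de|B]\prec\de^{1+\gamma}.
\]
If $\ph$ is strong, then $M=0$.
\end{prop}

\begin{proof}
We omit the subscript $\de$. For $\beta=\gamma,2\gamma,\dots,1+\gamma$, we construct an admissible $V$ such that $V_\alpha=0$ whenever $H_\alpha\ge\beta$, and such that $R=Y-\psi^V$ satisfies
\begin{equation}\label{ind}
\overline R\prec\de^\beta,\qquad R^\circ\prec\de^{\beta\wedge1/2}.
\end{equation}
Note that $R^\circ=Y^\circ$ does not depend on $V$. For $\beta=\gamma$, we take $V=0$. Assume now that (\ref{ind}) holds for some $\beta\le1$.

\emph{Step 1. The defect of $R$.} Write $\psi=\psi^V$, $f=\id+Y$ and $g=\id+\psi$, so that $f-g=R$. On each ball, outside a negligible event, the flow properties of $\ph$ and $\chi^V$ give
\[
\Delta R=(R'\circ f-R')+(\psi'\circ f-\psi'\circ g).
\]
By (\ref{tay}), $\Delta R\prec\de^{(\beta\wedge1/2)+\gamma}$, and the same bound follows for $\Delta R^\circ$.

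The conditional expectation satisfies a better bound. Since $R'$ and $f$ are independent given $B$,
\[
E[R'\circ f-R'|B]=E[\overline R{}'\circ f-\overline R{}'|B]\prec\de^{\beta+\gamma}.
\]
Since $\psi'$ and $g$ are functions of $B$, the second estimate in (\ref{tay}) gives
\[
E[\psi'\circ f-\psi'\circ g|B]-(D\psi'\circ g)\overline R\prec\de^{\gamma+(2\beta\wedge1)}.
\]
As $2\beta\wedge1\ge\beta$, we conclude that $\Delta\overline R\prec\de^{\beta+\gamma}$.

\emph{Step 2. The next terms.} Proposition \ref{sew}(2) shows that $R^\circ\prec\de^{(\beta+\gamma)\wedge1/2}$. Proposition \ref{sew}(1) provides smooth vector fields $U_\alpha$, equal to zero for $H_\alpha\ge\beta+\gamma$, with
\[
\overline R-\sum_\alpha U_\alpha Z^\alpha_\de\prec\de^{\beta+\gamma}.
\]
By (\ref{ind}) and orthogonality, we also have $U_\alpha=0$ for $H_\alpha<\beta$.

Suppose that $H\le1/4$ and that one of $U_1,\dots,U_d$ is non-zero. Then $\beta\le H<\beta+\gamma\le1/2$, so $V=0$ and $U_0=0$. It follows that $Y-\sum_iU_iB^i_\de\prec\de^{\beta+\gamma}$, and the $U_i$ commute by Proposition \ref{com}. In all cases, then, $V+U$ is admissible and Lemma \ref{pert} applies. Since $\gamma\le h$, it gives (\ref{ind}) for $V+U$ with exponent $\beta+\gamma$.

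\emph{Step 3. Conclusion.} At the last stage, where $\beta=1$, Step 1 shows that $\Delta Y^\circ\prec\de^{1/2+\gamma}$. Proposition \ref{sew}(2) then gives $M$ with $Y^\circ-M_\de\prec\de^{1/2+\gamma}$. With the final family $V$, set $Q=\overline R+Y^\circ-M_\de$. If $\ph$ is strong, then $Y^\circ=0$, and so $M=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1. The trajectories solve (\ref{eq}).} Take $V$ and $M$ from Proposition \ref{exp}. Let $\mathcal H_t$ be generated by $B$ and the maps $\ph_{u,v}$, $u\le v\le t$. The conditional law of a $\G_{t,t'}$-measurable variable given $\mathcal H_t$ is its conditional law given $B$. In particular, $M$ is a Brownian motion for this filtration.

Let $X$ be a trajectory of $\ph$. Fix $q$ and dyadic times $s<r\le t$ after its starting time, and work on $\Omega^q_{s,t}$. Let $T$ be the first time after $s$ at which $|X|\ge q$. Put $t_i=s+i\de$ and consider the $O(1/\de)$ indices with $t_i<r\wedge T$. Set
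\[
\xi_i=\chi_{t_i,t_{i+1}}(X_{t_i}),\qquad M^i=(M_\de\circ\theta_{t_i})(X_{t_i}),\qquad Q^i=(Q_\de\circ\theta_{t_i})(X_{t_i}).
\]
Outside a negligible event, $X_{t_{i+1}}=\xi_i+M^i+Q^i$ for all these $i$. Since $u_{t_i}(X_{t_i})=u_{t_{i+1}}(\xi_i)$, Taylor's formula gives, outside a negligible event and uniformly in $i$,
\[
u_{t_{i+1}}(X_{t_{i+1}})-u_{t_i}(X_{t_i})=Du_{t_{i+1}}(\xi_i)(M^i+Q^i)+\tfrac12D^2u_{t_{i+1}}(\xi_i)(M^i,M^i)+O(\de^{1+\gamma/2}).
\]
The coefficients are bounded and $\mathcal H_{t_i}$-measurable, and $\max_i|\xi_i-X_{t_i}|\to0$.

We now sum over $i$. The terms containing $Q^i$ tend to zero in $L^2$: their conditional means add up to a quantity $\prec\de^\gamma$, and the remaining martingale has variance $O(\de^{2\gamma-\e})$. The terms linear in $M^i$ are Riemann sums for the It\^o integral in (\ref{sol}). In the quadratic terms, we may replace $M^i\otimes M^i$ by its conditional mean $\de\,a(X_{t_i})$, because the difference is a martingale of variance $O(\de)$. Letting $\de\to0$ proves (\ref{sol}) on $[s,r\wedge T]$.

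\emph{Step 2. The converse.} Under the boundedness assumptions, $\chi$ is a flow of diffeomorphisms whose derivatives, and those of their inverses, are bounded on compact time intervals. Given $B$, (\ref{sol}) is then an It\^o equation for $u_r(X_r)$ on the whole of $\R^m$. Its drift and covariance are continuous in time and bounded with all their space derivatives. By \cite[Section 4.6]{Ku}, such an equation generates a continuous flow of smooth diffeomorphisms. Transforming back by $u_r^{-1}$ gives a flow $\ph$, which by It\^o's formula does not depend on the terminal time used in $u$. The map $\ph_{s,t}$ is a function of the increments of $B$ and $M$ on $[s,t]$, and this function commutes with the shifts. Since $M$ has stationary independent increments and is independent of $B$, conditions $(\mathrm H_2)$ and $(\mathrm H_3)$ follow.
\end{proof}

\begin{proof}[Proof of Corollary \ref{limits}]
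We have to check $(\mathrm H_3)$. Let $J_1,\dots,J_n$ be disjoint compact intervals, and let $[s_j,t_j]$ lie in the interior of $J_j$. Let $g_j$ be a bounded continuous function of finitely many values of a map. By the joint convergence in law, $\Gamma_j^\e=g_j(\ph^\e_{s_j,t_j})$ converges weakly in $L^2(\sigma(B))$ to $\Gamma_j=E[g_j(\ph_{s_j,t_j})|B]$. Hence $\Gamma_j$ is $\F_{J_j}$-measurable. In the same way, $\prod_j\Gamma_j^\e$ converges weakly to $E[\prod_jg_j(\ph_{s_j,t_j})|B]$.

Consider the joint covariance of the noises on $J_1,\dots,J_n$, as an operator on $\bigoplus_j\HH_{J_j}$. By Lemma \ref{angle}, it is invertible and differs from the identity by a Hilbert--Schmidt operator. By the Feldman--H\'ajek theorem, the joint law of these noises is equivalent to the product of their laws. Under the product law, weak-$*$ convergence of the bounded factors $\Gamma^\e_j$ implies that of their product, because product functions are total in $L^1$. This convergence passes to the equivalent law. Therefore,
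\[
E\Big[\prod_jg_j(\ph_{s_j,t_j})\Big|B\Big]=\prod_j\Gamma_j .
\]
Since $\ph_{s,t}=\lim_{\eta\downarrow0}\ph_{s+\eta,t-\eta}$, this identity extends to adjacent intervals, and the conditional law of $\ph_{s,t}$ is $\F_{s,t}$-measurable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{nogo}]
In both cases, Proposition \ref{exp} and Lemma \ref{pert} show that $Y_\de-\sum_iV_iB^i_\de\prec\de^\beta$ for some $\beta>H$. Comparing this with the assumption, we get $W_i=V_i$. The conclusions now follow from Theorem \ref{main}.
\end{proof}

\end{document}
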